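# Complete bounded embedded minimal surfaces in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unit ball of $\mathbb R^3$ contains a complete, properly embedded minimal surface. This answers Yau's question whether a complete bounded minimal surface can be embedded. More generally, every embedded minimal surface near a compact convex set can be approximated by complete minimal surfaces, with one end and infinite genus, that are properly embedded in any given convex domain containing the set.

## 1. Introduction

Nadirashvili [Na] disproved Calabi's conjecture by constructing a complete bounded *immersed* minimal disc in $\mathbb R^3$. Immersed examples can be proper in convex bodies [MM] and can have arbitrary topology [FMM]. They can have any conformal structure with finite genus, countably many ends and no point ends [AF], or have Cantor ends [Fo].

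Yau [Ya] asked whether a complete bounded minimal surface can be *embedded*. The known results in $\mathbb R^3$ are negative. A complete embedded minimal surface is proper, hence unbounded, if it has finite topology (Colding and Minicozzi [CM]), or finite genus and countably many ends (Meeks, Pérez and Ros [MPR]). Martín, Meeks, Nadirashvili, Pérez and Ros conjectured that bounded examples of infinite genus exist [FMM, Conjecture 1]. The existence question is recorded as open in [Al]. Bounded embedded examples are known in higher codimension [AF], and Aryan and McWeeney [AM] recently constructed non-proper complete embedded minimal hypersurfaces in $\mathbb R^n$ for $n\ge4$.

**Theorem 1.** *Every convex domain $D\subset\mathbb R^3$ contains a complete, connected minimal surface with one end and infinite genus that is properly embedded in $D$. In particular, there are complete bounded embedded minimal surfaces in $\mathbb R^3$.*

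*Moreover, let $K\subset D$ be compact and convex, and let $\Sigma$ be a minimal surface, possibly disconnected, that is properly embedded in a neighbourhood of $K$. Then a sequence of such surfaces converges to $\Sigma$ near $K$, smoothly and with multiplicity one.*

So the genus hypothesis in [CM, MPR] cannot be dropped, even for one end. The second statement is a Runge theorem for embedded minimal surfaces, and it includes the case $D=\mathbb R^3$. We do not treat the other topological types or the non-convex domains in the conjecture of [FMM].

It is natural to try to desingularize an immersed example. As Kapouleas explains in [K2], triple points obstruct this. Our proof has three steps.

1. We desingularize a single double curve, with no symmetry assumption (§§2–3). Iterating at smaller and smaller scales removes all self-intersections, including triple points, from surfaces that are suitably assembled from embedded pieces (§4).
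2. We show that an embedded minimal surface can be stopped at a plane (§5). We fold it into the plane and balance the force along the fold by a row of small catenoids. The result is assembled as step 1 requires.
3. Repeating step 2, we make the surface avoid a labyrinth of discs, which forces completeness (§6).

Gluing with Scherk towers goes back to Traizet [Tr] and Kapouleas [K1], and a general desingularization theorem is announced and outlined in [K2]. We prove the version we need. The proof borrows Whitham's conservation of wave action, a hemisphere argument of Montiel and Ros [MR], and Simon's scaling method [Si]. The labyrinths come from the work of Globevnik [Gl] and Alarcón, Globevnik and López [AGL] on complex hypersurfaces.

### Conventions

A *surface over* a compact set $K$ is a proper minimal immersion $X:M\to U$, where $U$ is an open neighbourhood of $K$ that we may shrink. Here $M$ has no boundary and may be disconnected or empty. It has no compact components. The surface is *embedded over $K$* if $X$ is injective on $X^{-1}(K)$, and hence over a neighbourhood of $K$. *Approximation over $K$* means smooth convergence with multiplicity one near $K$. Since $K$ can always be enlarged slightly first, successive approximations can be composed.

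Let $L=\Delta+|A|^2$ be the Jacobi operator. It acts on normal fields, or on functions where a unit normal $\nu$ is chosen. We use two standard consequences of unique continuation on such an $M$.

* **(F1)** $L$ is surjective on smooth normal fields, and Jacobi fields on finitely many small disjoint discs can be approximated by global ones [Ma].
* **(F2)** Every compact subset of $M$ lies in a smooth compact domain on which $L$ has no Dirichlet kernel, because Dirichlet eigenvalues are strictly monotone in the domain.

They imply **general position**: a surface over $K$ can be perturbed so that any two sheets meet transversally. Indeed, for $p\ne p'$, (F1) gives a Jacobi field that vanishes at $p'$ but not at $p$. By (F2) and the implicit function theorem, finitely many such fields integrate on a compact domain to a family $X_b$ of minimal immersions. With enough fields, $(p,p',b)\mapsto X_b(p)-X_b(p')$ is a submersion at its off-diagonal zeros, and Sard's theorem applies.

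## 2. Scherk towers

A *Scherk tower* $S$ is a surface similar to
$$\cos^2\alpha\,\cosh\frac{x_1}{\cos\alpha}-\sin^2\alpha\,\cosh\frac{x_2}{\sin\alpha}=\cos x_3,\qquad 0<\alpha<\pi/2 .$$
It is minimal, embedded and periodic. We write $2\pi e$ for its period vector. Its four wings are exponentially asymptotic to half-planes parallel to the four halves of two planes meeting at angle $2\alpha$. The Gauss map identifies the quotient $T$ conformally with $S^2$ minus four points of the equator $e^\perp$, and turns $Lu=0$ into $(\Delta_{S^2}+2)u=0$. The Jacobi field $Z=e\cdot\nu$ decays exponentially on the wings. Put
$$m(S)=|e|^{-2}\int_TZ^2\,dA>0 .$$
This quantity scales like an area.

**Lemma 2.** *A Jacobi field $w$ on $S$ with $|w|\le C(1+|x|)^{1/2}$ equals $V\cdot\nu$ for some $V\in\mathbb R^3$.*

*Proof.* For $0<\xi<1$, consider $L$ on functions that are multiplied by $e^{2\pi i\xi}$ under the period. They have no zero Fourier mode on the cylindrical ends of $T$, so $L$ is self-adjoint and Fredholm in $L^2$.

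Let $u$ lie in its kernel, and let $Q(v)=\int_T|\nabla v|^2-|A|^2|v|^2$. Let $Z_\pm$ be the restrictions of $Z$ to the two hemispheres. They vanish on the equator, so they extend quasi-periodically, and $Q$ vanishes on the span of $u,Z_+,Z_-$. Choose $u'=u-c_+Z_+-c_-Z_-$ with spherical mean zero on each hemisphere. The first nonzero Neumann eigenvalue of a hemisphere is $2$, so $Q(u')=0$ forces $u'$ to be linear in $\nu$ on each hemisphere. By unique continuation $u$ is linear in $\nu$ on $S$. It is therefore periodic, so $u=0$.

Thus $L$ is invertible. The inverse depends smoothly on $\xi$ and sends compactly supported data to exponentially decaying functions.

Let $f\in C_c^\infty(S)$ have translates $f_k$, and let $c\in C_c^\infty(0,1)$. Then
$$v=\int_0^1c(\xi)\,L^{-1}\Big(\sum_ke^{2\pi ik\xi}f_k\Big)d\xi$$
decays faster than any power of $|x|$, so $\int_SwLv=0$. Hence the Fourier transform of the sequence $\int wf_k$ is supported at $\xi=0$, and the sequence is a polynomial in $k$. It is $O(|k|^{1/2})$, hence constant. So $w$ is periodic. Its growth at the punctures of $S^2$ is sublogarithmic, so it extends to a first eigenfunction of $S^2$. ∎

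Write the position vector of $S$, with any origin, as $x=\theta e+y$, where $y$ is periodic and $\theta-x\cdot e/|e|^2$ converges exponentially to a constant on each end. Put
$$Z_1=y\cdot\nu,\qquad G=Z|\nabla\theta|^2+2\nabla\theta\cdot\nabla Z_1+Z_1\Delta\theta .\tag{2.1}$$

**Lemma 3.** $\int_TGZ\,dA=-2m(S)$.

*Proof.* The dilation field $Z^\sharp=x\cdot\nu=\theta Z+Z_1$ is a Jacobi field. Integration by parts gives
$$\int GZ=\int\nabla\theta\cdot(Z\nabla Z^\sharp-Z^\sharp\nabla Z).$$
The vector field in brackets is periodic, divergence free and exponentially decaying. So we may assume $\theta=x\cdot e/|e|^2$, and by scaling $|e|=1$.

Then $\nabla\theta=e^\top$, $\Delta\theta=0$, $\nabla Z=d\nu(e^\top)$ and $\nabla Z_1=d\nu(y^\top)-Ze^\top$. Hence $GZ=y^\top\cdot\nabla(Z^2)-Z^2|e^\top|^2$. Since $\operatorname{div}y^\top=2-|e^\top|^2$, the integral is $-2\int Z^2$. ∎

## 3. Surgery along one double curve

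**Theorem 4.** *Let $X:M\to U$ be a surface over $K$. Let $\Gamma^1,\Gamma^2\subset M$ be disjoint, connected, two-sided, properly embedded curves. Suppose that $X$ maps each bijectively onto the same curve $\gamma$, and that the two sheets are transverse along $\gamma$.*

*Then there is a sequence of surfaces over $K$, obtained by replacing shrinking neighbourhoods of $\Gamma^1\cup\Gamma^2$ by new pieces, such that near $K$:*

1. *the immersions converge smoothly to $X$ away from $\Gamma^1\cup\Gamma^2$;*
2. *the new pieces converge to $\gamma$, and after rescaling at any point of $\gamma$ they subconverge to a Scherk tower joining the four half-sheets;*
3. *the part corresponding to a fixed small neighbourhood of $\Gamma^1\cup\Gamma^2$ is embedded.*

Other sheets of $X$ may cross $\gamma$. They play no role in the proof.

### 3.1. A two-scale ansatz

Identify both curves with $\Gamma$, a circle or an open interval. We always work over compact subsets of $M$ and $\Gamma$, and all estimates are uniform there.

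Let $S_s$ be the tower whose wings are parallel to the four half-sheets at $\gamma(s)$, scaled so that $m(S_s)=1$. Choose the parameter $s$ so that its period is $2\pi\gamma'(s)$.

Cutting $M$ along the two curves gives a surface $M^c$ with four boundary collars. Choose coordinates $(\rho,s)\in[0,1)\times\Gamma$ on them, write $X_i$ for the restrictions of $X$, and arrange that $\partial_\rho X_i(0,s)$ is orthogonal to $\gamma'(s)$ and has the same length.

Fix a four-punctured sphere $T$ with smooth maps $\theta:T\to\mathbb R/2\pi\mathbb Z$ and $r:T\to[0,\infty)$. Here $r$ is supported in the four ends, and $(r,\theta)$ are cylindrical coordinates on each end for $r\ge1$.

Let $\mathcal E$ be the space of smooth functions of $(P,s)\in T\times\Gamma$ all of whose derivatives are $O(e^{-\delta r})$ for every $\delta<1$. Let $\mathcal B$ consist of the smooth functions that equal, on each end, a function of $s$ plus an element of $\mathcal E$. On the cyclic cover of $T$ where $\theta$ is real valued, we parametrize $S_s$ by
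$$\theta\gamma'(s)+r\,\partial_\rho X_i(0,s)+W_0(P,s),\qquad W_0\in\mathcal B^3,$$
where $i$ is the index of the end containing $P$. On these towers,
$$Lu=f\in\mathcal E\text{ has a solution }u\in\mathcal B\iff\int_Tf\nu\,dA=0\text{ for all }s.\tag{3.1}$$
This is the Fredholm alternative for $\Delta_{S^2}+2$, with right side in $L^p$ for all $p<2$. The solution can be taken smooth in $s$, since the operators form a smooth Fredholm family on the weighted spaces with kernel of constant dimension.

Our unknown is $\mathbf p=(\tilde X,W,\kappa)$, close to $\mathbf p_0=(X,W_0,1)$. Here $\tilde X:M^c\to\mathbb R^3$ is smooth and has the same values $\tilde\gamma(s)$ on all four boundary curves, $W\in\mathcal B^3$, and $\kappa\in C^\infty(\Gamma)$. Fix a cutoff $\chi$ equal to $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. For small $\tau>0$ put
$$\Psi(P,s)=\tilde X_i(\tau r,s)+\tau\chi(\tau r)W(P,s)\qquad(\tau r<1).$$
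Restrict $\Psi$ to the leaves
$$\theta=t+\varphi(s)/\tau,\qquad\varphi'=1/\kappa,\quad t\in\mathbb R/2\pi\mathbb Z .$$
A leaf is locally parametrized by $P$, and on the ends by $(\rho,s)=(\tau r,s)$. For $\rho\ge\frac12$ we have $\Psi=\tilde X$, so the leaf and the rest of $M^c$ fit together into an immersed surface $M_{\tau,t}$. If $\Gamma$ is a circle, the leaves close up when
$$\oint ds/\kappa\in2\pi\tau\mathbb Z .\tag{3.2}$$
We do not impose this yet.

Differentiation along the leaves is $d_P+\tau\kappa\,d\theta\,\partial_s$. So along a leaf
$$\tau^{-1}d\Psi=(\partial_\rho\tilde X_i+\tau\chi'W)\,dr+\kappa(\partial_s\tilde X_i+\tau\chi\,\partial_sW)\,d\theta+\chi\,d_PW .$$
This extends smoothly to $\tau=0$, where it is the differential of the periodic surface
$$\theta\kappa\tilde\gamma'(s)+r\,\partial_\rho\tilde X_i(0,s)+W(\cdot,s).\tag{3.3}$$
Hence the unit normal $\nu$ of the leaves, their metric multiplied by $\tau^{-2}$, and the rescaled mean curvature $h=\tau H$ all extend smoothly to $\tau=0$. Our convention is $H=\operatorname{tr}d\nu$.

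### 3.2. A solution to all orders

**Proposition 5.** *There is a smooth family $\mathbf p_\tau$ starting at $\mathbf p_0$ for which the mean curvature is $O(\tau^\infty)$, together with all its derivatives, including those in $t$ and $\tau$.*

*Proof.* We define three quantities depending on $(\tau,\mathbf p)$. Let $a_i(s)$ be the limit of $W$ on the $i$-th end, and let $\beta(r)$ be a cutoff equal to $0$ for $r\le1$ and $1$ for $r\ge2$.

* $\mathcal O\in C^\infty(M^c)$ is the mean curvature of the map obtained from $\tilde X$ by adding $\tau\chi(\rho)a_i(s)$ on the collars.
* $\mathcal I=h-\tau\beta(r)\mathcal O(\tau r,s)$, extended by zero for $\tau r\ge\frac12$.
* $\mathcal M(s)=\tau^{-2}\int_{T\times\{s\}}\omega$, where $\omega(a,b)=\det(\nu,d\Psi(a),d\Psi(b))$ is a 2-form on $T\times\Gamma$. The integrand vanishes for $\tau r\ge\frac12$.

For $r\ge2$, both $\mathcal I$ and the integrand of $\mathcal M$ are smooth expressions that vanish when the jet of $W-a_i$ vanishes. Differentiating them in $\tau$ only produces powers of $r$. So $(\mathcal O,\mathcal I,\mathcal M)$ is smooth in $(\tau,\mathbf p)$ up to $\tau=0$, with $\mathcal I$ taking values in $\mathcal E$.

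Let $Z_0=\gamma'\cdot\nu$ on $S_s$. With an additional unknown $\lambda\in C^\infty(\Gamma)$, consider the system
$$\mathcal O=0,\qquad\mathcal I=\lambda Z_0,\qquad\mathcal M=1.\tag{3.4}$$
It holds at $(\tau,\mathbf p,\lambda)=(0,\mathbf p_0,0)$. For the last equation, note that there $\mathcal M=\int_T(1-\nabla\theta\cdot e^\top)\,dA$ with $e=\gamma'$. Since $e^\top$ is divergence free and has no flux through the ends, we may replace $\theta$ by $x\cdot e/|e|^2$. This gives $\mathcal M=m(S_s)=1$.

The linearization of (3.4) in $(\mathbf p,\lambda)$ at this point is surjective, as three kinds of variations show.

*(i) Prescribing the variation of $\mathcal I-\lambda Z_0$.* Vary $\tilde X_i$ by $\rho\chi(\rho)b_i(s)\nu_i$, where $\nu_i(s)$ is the limiting normal of the $i$-th wing. By (3.3), $\mathcal I$ varies by $-L(rb_i\nu_i\cdot\nu)\in\mathcal E$. By Green's formula, the integral of this against $\nu$ is $-2\pi\sum b_i\nu_i$, an arbitrary vector orthogonal to $\gamma'$. The vector $\int Z_0\nu$ has a nonzero $\gamma'$ component. So $b_i$ and $\lambda$ remove the obstruction in (3.1), and a variation of $W$ does the rest.

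*(ii) Prescribing the variation of $\mathcal O$ without changing $\mathcal I$.* Given $f$ smooth on $M^c$, we can solve $Lv=f$ with $v$ smooth on $M^c$ and $C^1$ on $M$. To do so, solve to infinite order at $\rho=0$ with zero Cauchy data, using Borel's lemma. The remainder is smooth on $M$, and (F1) removes it.

By transversality, we can add a smooth tangent field to $v$ so that the resulting field $v'$ has equal values on $\Gamma^1$ and $\Gamma^2$. Opposite half-sheets of $X+\epsilon v'$ remain tangent. So we can vary $W$ in such a way that (3.3) remains a Scherk tower, and the derivative of $W$ at $\epsilon=0$ lies in $\mathcal B^3$.

*(iii) Prescribing the variation of $\mathcal M$ without changing $\mathcal O$ or $\mathcal I$.* Multiply $W$ and $\kappa$ by $1+\epsilon b(s)$, and reparametrize the collars so that $\partial_\rho\tilde X_i(0,s)$ is multiplied by the same factor. This dilates (3.3) and multiplies $\mathcal M$ by $(1+\epsilon b)^2$.

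We can therefore solve (3.4) in formal power series in $\tau$, order by order. Borel's lemma gives smooth families $\mathbf p_\tau,\lambda_\tau$ that solve it up to $O(\tau^\infty)$.

It remains to show that $\lambda_\tau=O(\tau^\infty)$. Evaluating on two vectors tangent to a leaf and a third vector shows that $d\omega=H\,\Psi^*(dx_1\wedge dx_2\wedge dx_3)$. Since $\Psi$ is independent of $\theta$ for $\tau r\ge\frac12$, Stokes' theorem gives
$$\tau\mathcal M'(s)=\int_Th\,(\nu\cdot\partial_s\Psi)\,d\hat A,$$
where $d\hat A$ is the rescaled area form of the leaves. The left side is $O(\tau^\infty)$. The right side is $\lambda_\tau\big(\int_TZ_0^2+o(1)\big)+O(\tau^\infty)$. So the Taylor series of $\lambda_\tau$ vanishes. ∎

Use this family from now on. Parametrize a leaf locally by $s=\varphi^{-1}(\tau(\theta-t))$, and put
$$Z=\kappa\,\nu\cdot\partial_s\Psi,\qquad Z_1=\nu\cdot\partial_\tau\Psi-(\partial_\tau\varphi)Z .$$
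The variations $\partial_t$ and $\tau\partial_\tau$ of the leaf have normal components $-\tau Z$ and $\varphi Z+\tau Z_1$. Therefore
$$LZ=O(\tau^\infty),\qquad L(\varphi Z+\tau Z_1)=O(\tau^\infty).\tag{3.5}$$

On the ends, $\Psi$ is a smooth function of $(\tau,\tau r,s)$ plus $\tau$ times an element of $\mathcal E$. The $\rho$ and $s$ derivatives of that smooth function are tangent to the leaf modulo $\mathcal E$. Hence $Z$ is bounded in $\mathcal E$ and vanishes for $\tau r\ge\frac12$, while $Z_1$ is a smooth function of $(\tau,\tau r,s)$ plus an element of $\mathcal E$.

At $\tau=0$ these are the functions $Z,Z_1$ of §2, for some choice of origin. Define $G_\tau$ by (2.1), using the rescaled metric. Then
$$G_\tau=O(e^{-r/2}+\tau),\qquad G_\tau\to G\ \text{ locally uniformly}.\tag{3.6}$$

### 3.3. The linear estimate

If $\Gamma$ is a circle, restrict $\tau$ to a sequence tending to $0$ on which (3.2) holds. Such a sequence exists by continuity.

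Fix a small $R_0$. For $10\tau\le R\le R_0$, let $N(s_0,R)$ be the part of the leaf where $|s-s_0|\le R$ and $\tau r\le R$. It contains a full period of the core of the tower. So for $V\in\mathbb R^3$, with normal part $V^\perp$,
$$|V|\le C\sup_{N(s_0,R)}|V^\perp| .\tag{3.7}$$

Let $\tau\to0$, with arbitrary phases $t$. Take scales $\ell$ such that either $\ell\equiv1$, or $\ell\to0$ and $\tau/\ell\to0$. Suppose that normal fields $w_\tau$ and vectors $V_\tau(s)$ satisfy
$$\|Lw_\tau\|_{L^2}=o(\tau),\qquad|w_\tau-V_\tau(s)^\perp|\le C(R/\ell)^{1/2}\ \text{ on every }N(s,R),\tag{3.8}$$
and that $V_\tau$ is bounded at some base points $s_\tau$.

Dilate by $1/\ell$ about the base points. The leaves subconverge to the two sheets of $X$ if $\ell\equiv1$, and to two transverse planes otherwise. By (3.7), $V_\tau$ satisfies a uniform Hölder bound down to the rescaled length $\tau/\ell$. So along a subsequence $V_\tau\to V$ locally uniformly on the limit curve, and $w_\tau\to w$ locally uniformly off it. The field $w$ is a Jacobi field off the curve. It is continuous on each sheet and equals $V^\perp$ on the curve.

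**Lemma 6.** *(a) $w$ is a smooth Jacobi field on each of the two sheets.*

*(b) If $w=0$, then $V=\psi\gamma'$, where $\psi$ is an affine function of the rescaled parameter $s$.*

*Proof.* (a) Work in the dilated picture. Take a compactly supported vector field $\xi$ along the curve $\tilde\gamma$. Extend it to $\mathbb R^3$, with small support, so that along the curve $D\xi$ is a multiple of the identity plus a skew matrix. This is possible because only $D\xi(\tilde\gamma')$ is prescribed, and the extensions can be chosen to converge smoothly. We have
$$L(\xi\cdot\nu)=\sum_iD^2\xi(e_i,e_i)\cdot\nu+2\sum_iD_{e_i}\xi\cdot d\nu(e_i)+O(\tau^\infty).$$
The second sum is at most $C|A|\operatorname{dist}(\cdot,\tilde\gamma)+O(\tau^\infty)$, which is uniformly bounded. So we may pass to the limit in $\int w_\tau\cdot L\xi^\perp=o(1)$. This gives $\mu_1(\xi^\perp)+\mu_2(\xi^\perp)=0$, where $\mu_j(v)=\int w\cdot Lv$ over the $j$-th sheet.

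The distribution $\mu_j$ is supported on the curve, and it annihilates every $v$ that vanishes there. Indeed, cut such a $v$ off at distance $\delta$ from the curve to get $v_\delta$. Then $\mu_j(v)=\mu_j(v_\delta)$, and $Lv_\delta$ is bounded in $L^1$ and tends to zero as a distribution. Since $w$ is continuous, $\mu_j(v_\delta)\to0$.

Now take $\xi$ tangent to the second sheet along the curve. By transversality we get $\mu_1=0$. Likewise $\mu_2=0$.

(b) The vector $V$ is tangent to both sheets, so $V=\psi\gamma'$. Return to the original scale, normalize $\varphi(s_\tau)=0$, and let $\eta$ be a test function on an interval. Put
$$v=\chi(\tau r/\ell)\Big(\eta(\varphi/\ell)Z+\frac\tau\ell\,\eta'(\varphi/\ell)Z_1\Big).$$
When we apply $L$, the terms containing $\eta$ and $\eta'$ cancel by (3.5), except for those in which $\chi$ is differentiated. Since $d\varphi=\tau\,d\theta$ on the leaf, we obtain
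$$\frac\ell\tau Lv=\frac1{\tau\ell}\,\chi\,\eta''(\varphi/\ell)\,G_\tau+O(\ell^{-2})$$
on a set of area $O(\ell^2)$.

Integrate against $w_\tau$. The left side tends to $0$ by (3.8). The error term and the $O(\tau)$ part of (3.6) contribute $o(1)$, because $w=0$. For bounded $r$ we have $w_\tau=\psi Z+o(1)$. Each period has length $2\pi\tau$ in $\varphi$, and the area form is $\tau^2d\hat A$. Summing over the periods and using Lemma 3, we get
$$0=\frac1{2\pi}\int\psi\,\eta''\Big(\int_TGZ\Big)=-\frac1\pi\int\psi\,\eta'' .\qquad∎$$

We now fix a region $\Omega_\tau\subset M_{\tau,t}$ and a class of *admissible* normal fields.

* If $\Gamma$ is a circle, $\Omega_\tau$ corresponds to a domain as in (F2) whose interior contains $X^{-1}(K)$ and the collars. A field $u\in H^2(\Omega_\tau)$ is admissible if it vanishes on the boundary and $\int uZ=0$.
* If $\Gamma$ is an interval, $\Omega_\tau$ is the preimage of an open set $U'$ with $K\subset U'\Subset U$. The admissible fields are the smooth ones with compact support.

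**Proposition 7.** *For small $\tau$ and all $t$, admissible fields satisfy $\|u\|_\infty\le\tau^{-2}\|Lu\|_{L^2}$.*

*Proof.* Otherwise there is a sequence with $\tau\to0$, $\|u_\tau\|_\infty=1$ and $\|Lu_\tau\|_{L^2}<\tau^2$. Put
$$E(s,R)=\min_{V\in\mathbb R^3}\sup_{N(s,R)}|u_\tau-V^\perp|,\qquad\Lambda_\tau=\sup_{s,R}R^{-1/2}E(s,R).$$
By (3.7), minimizers at radii $R$ and $2R$ differ by at most $C\Lambda_\tau R^{1/2}$. Summing over dyadic radii, the minimizer at radius $10\tau$ approximates $u_\tau$ within $C\Lambda_\tau R^{1/2}$ on every $N(s,R)$.

Suppose that $\Lambda_\tau\to\infty$. Choose $(s_\tau,\ell)$ attaining at least half of the supremum. Then $\ell\to0$ and $E(s_\tau,\ell)\ge\tau^{1/2}$. Subtract the minimizing field $V^\perp$ from $u_\tau$ and divide by $E(s_\tau,\ell)$. The resulting fields $w_\tau$ satisfy (3.8), and on $N(s_\tau,\ell)$ they have distance $1$ from the space of fields $V^\perp$.

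If $\ell/\tau$ is bounded along a subsequence, then $w_\tau$ subconverges to a Jacobi field on a Scherk tower with growth $O(|x|^{1/2})$. Lemma 2 contradicts the distance being $1$.

If $\ell/\tau\to\infty$, Lemma 6(a) shows that $w$ is harmonic on each of two planes. It grows sublinearly, so it is constant on each. After subtracting one field $V_0^\perp$ we have $w=0$. By Lemma 6(b) and the growth bound, $V$ is then a constant vector tangent to the axis, and we subtract it too. By (3.8), what remains tends to zero uniformly on $N(s_\tau,\ell)$. This is again a contradiction.

So $\Lambda_\tau$ is bounded, and (3.8) holds for $u_\tau$ with $\ell=1$. By Lemma 6(a), the limit is a Jacobi field on the uncut surface. It vanishes, by (F2) if $\Gamma$ is a circle and by unique continuation otherwise.

By Lemma 6(b), $\psi$ is affine. On an interval it has compact support, so it vanishes. On a circle it is constant, and it vanishes by passing to the limit in $\tau^{-1}\int u_\tau Z=0$. Now (3.8) and elliptic estimates give $\|u_\tau\|_\infty\to0$, a contradiction. ∎

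### 3.4. Proof of Theorem 4

The dilated surfaces $\tau^{-1}M_{\tau,t}$ have uniformly bounded geometry, so all Schauder constants are bounded by fixed powers of $\tau^{-1}$. The normal projection of the mean curvature vector of the graph of $u$ is $\vec H+Lu+\mathcal Q(u)$. Here $\vec H=O(\tau^\infty)$, and $\mathcal Q$ satisfies the usual quadratic estimates with such constants.

*$\Gamma$ is an interval.* By duality, Proposition 7 gives a right inverse $\mathcal G$ of $L$ on $L^2(\Omega_\tau)$ of norm $O(\tau^{-2})$. Let $\chi_1\in C_c^\infty(U')$ equal $1$ near $K$. By interior estimates, the map $f\mapsto-\chi_1(\vec H+\mathcal Q(\mathcal Gf))$ is a contraction of the ball of radius $\tau^k$ in $C^{0,1/2}$, for each large $k$ and small $\tau$. Its fixed point gives $u=\mathcal Gf=O(\tau^\infty)$, whose graph is minimal near $K$.

*$\Gamma$ is a circle.* Let $\Pi$ be the $L^2$ projection onto $Z^\perp$. For admissible $u$, (3.5) gives $\int ZLu=O(\tau^\infty)\|u\|_\infty$. So by Proposition 7 the self-adjoint operator $\Pi L$ is invertible on admissible fields, with polynomially bounded inverse. The contraction principle gives a unique small admissible $u_t=O(\tau^\infty)$ with
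$$\vec H+Lu_t+\mathcal Q(u_t)=c(t)Z\nu,\qquad c(t)\in\mathbb R .$$
Differentiating this equation gives $\partial_tu_t=O(\tau^\infty)$.

The graphs have a fixed boundary, and their area is a smooth periodic function of $t$. By the first variation formula its derivative is $c(t)\big(\tau\int Z^2+O(\tau^\infty)\big)$, and $\int Z^2$ is comparable to $\tau$. At a critical value of the parameter $t$ we therefore have $c(t)=0$, and the graph is minimal.

In both cases, properties 1 and 2 hold by construction. For property 3, suppose there were double points and rescale about them by the larger of $\tau$ and their distance from $\gamma$. The limit is a Scherk tower, or the four half-sheets away from their common edge. Both are embedded, which is a contradiction. ∎

## 4. Surfaces assembled from embedded pieces

Call a surface $X:M\to U$ over $K$ *layered* if $M=M_0\cup C_1\cup\dots\cup C_n$, where the $C_j$ are disjoint, closed, orientable subsurfaces with possibly empty boundaries, $M_0$ is the closure of their complement, and the following hold over $K$.

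* **(L1)** $X$ is injective on $M_0$ and on each $C_j$.
* **(L2)** No point of $\partial C_j$ has the same image as another point of $M_0\cup C_1\cup\dots\cup C_j$.

Points of any multiplicity are allowed.

**Proposition 8.** *Finitely many arbitrarily small perturbations and surgeries turn a layered surface over $K$ into an embedded surface over $K$. The result lies in any prescribed neighbourhood of $X(M)$. It approximates $X$ over any compact subset of $K$ over which $X$ is embedded.*

*Proof.* Conditions (L1) and (L2) persist under small perturbations and slight enlargements of $K$. Put $X$ in general position.

By (L2), the double points of $X|_{M_0\cup C_1}$ avoid the image of every $\partial C_j$. So they form disjoint properly embedded curves, each with one preimage in the interior of $M_0$ and one in the interior of $C_1$. The preimage in $C_1$ is two-sided. So is the other, because the normal bundle of a curve in $\mathbb R^3$ is orientable.

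Enlarge $K$ slightly so that its boundary is smooth and transverse to these curves. The number of their components in $K$ is then finite and stable under perturbation. Applying Theorem 4 to one curve reduces this number. After finitely many applications, $M_0\cup C_1$ has become a piece that is embedded over $K$.

The surgeries take place at positive distance from the images of the $\partial C_j$. So the new surface is layered, with this piece as $M_0$ and with the perturbed pieces $C_2,\dots,C_n$. Conclude by induction on $n$. ∎

## 5. Stopping a minimal surface at a plane

**Theorem 9.** *Let $Q$ be compact and convex, let $\Sigma$ be embedded over $Q\cap\{x_3\le0\}$, and let $\varepsilon>0$. Then $\Sigma$ can be approximated over $Q\cap\{x_3\le0\}$ by surfaces that are embedded over $Q$ and contained in $\{x_3<\varepsilon\}$.*

By Proposition 8, it suffices to construct layered surfaces over $Q$ with the other two properties. The notation of this section is independent of §§2–3.

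### 5.1. Folding

Choose a smooth convex body $Q'$ slightly larger than $Q$, with boundary transverse to $\Sigma$. Choose a small $h\in(0,\varepsilon)$ that is a regular value of $x_3$ on $\Sigma\cap Q'$ and on $\Sigma\cap\partial Q'$. We may assume that $\Sigma$ is properly embedded in a convex neighbourhood of $Q'\cap\{x_3\le2h\}$, so it is orientable.

Near height $h$, the surface $\Sigma\cap Q'$ is a finite union of disjoint bands. Cut each band along a level curve $\Gamma_l$, using distinct heights $h_l$ close to $h$. Let $\Sigma_-$ be the part of $\Sigma\cap\operatorname{int}Q'$ below the cuts. If there are no bands, $\Sigma_-$ already proves the theorem.

Along each $\Gamma_l$, attach a component of $(\operatorname{int}Q'\cap\{x_3=h_l\})\setminus\Gamma_l$ that reaches $\partial Q'$. This gives an abstract open surface $S$ of finite topology and a piecewise minimal map $X^S:S\to\mathbb R^3$.

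A real analytic parametrization $\gamma$ of $\Gamma_l$ extends to a conformal coordinate $z$ on both sides, with $\Sigma_-$ in $\operatorname{Im}z\le0$. This makes $S$ a Riemann surface. Choose a compact subsurface $S_0$ that is a deformation retract of $S$ and contains $(X^S)^{-1}(Q)$ in its interior. We arrange that each component of $\Gamma=S_0\cap\bigcup\Gamma_l$ is $\mathbb R/\pi\mathbb Z$ or $[0,\pi]$ in the coordinate $z$. In the second case we let $\partial S_0$ be $\{\operatorname{Re}z=0\}$ and $\{\operatorname{Re}z=\pi\}$ near the endpoints.

By the minimum principle for $x_3$, every component of $\Sigma_-$ reaches $\partial Q'$. So $S\setminus\Gamma$ has no relatively compact component. That is, $\Gamma$ is Runge in $S$.

### 5.2. Spinors and two models

For $s,t\in\mathbb C^2$ put
$$s\odot t=\big(s_1t_1-s_2t_2,\ i(s_1t_1+s_2t_2),\ s_1t_2+s_2t_1\big),\qquad s^2=s\odot s,\qquad Js=(-\bar s_2,\bar s_1).$$
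The map $J$ is antilinear, with $J^2=-1$ and $(Js)^2=-\overline{s^2}$. The vector $s\odot Js$ is real. Together with $\operatorname{Re}s^2$ and $\operatorname{Im}s^2$ it forms an orthogonal frame of vectors of length $|s|^2$.

In the spinor form of the Weierstrass representation, a conformal minimal immersion is $\operatorname{Re}\int s^2dz$. Here $s\sqrt{dz}$ is a pair of holomorphic sections, without common zeros, of a square root of the canonical bundle.

Let $s_-$ and $s_+$ be the spinors of $\Sigma$ and of the planar pieces. Both extend holomorphically across $\Gamma$. On $\Gamma$ we have $\operatorname{Re}s_\pm^2=\gamma'$, and the angle between $\operatorname{Im}s_+^2$ and $\operatorname{Im}s_-^2$ lies in $(0,\pi)$. For real $a$,
$$(f\mp iaJf)^2=(1+a^2)\operatorname{Re}f^2+i\big((1-a^2)\operatorname{Im}f^2\mp2a\,f\odot Jf\big),$$
and these two imaginary parts make the angle $4\arctan|a|$ when $|a|<1$. So, gluing the two spin bundles along $\Gamma$ with the appropriate sign, we can write
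$$s_\pm=f\mp ig\ \text{ near }\Gamma,\qquad g=aJf\ \text{ on }\Gamma,\qquad0<|a|<1,\tag{5.1}$$
with $f,g$ holomorphic and $a$ a real function on $\Gamma$.

On $\Gamma$ put $n=-f\odot g/|f\odot g|$. This unit vector is orthogonal to $f^2$ and $g^2$. It is not vertical, since it is orthogonal to $\operatorname{Im}(s_+^2+s_-^2)$, which is not horizontal. Equivalently, $g_1g_2\ne0$.

**The periodic model.** Freeze $f$ and $g$ at a point of $\Gamma$, and consider the spinor $f+g\cot w$ on $\mathbb C\setminus\pi\mathbb Z$. Up to a similarity it is $(1,a\cot w)$. With $w=u+iv$ and $\sigma=|\sin w|^2=\sin^2u+\sinh^2v$, the surface is
$$\Big((1+a^2)u+\frac{a^2\sin2u}{2\sigma},\ \ -(1-a^2)v-\frac{a^2\sinh2v}{2\sigma},\ \ a\log\sigma\Big).$$
The third coordinate determines $\sigma$, and then the second determines $v$. For fixed $\sigma$, the first is strictly increasing in $u$ if $\sigma\ge\frac12$, and also on each interval $|u-k\pi|\le\pi/4$. Hence:

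**(P)** *The model is injective on $\{\sigma\ge\frac12\}$ and on each component of $\{0<\sigma\le\frac12\}$. No point with $\sigma=\frac12$ has the same image as another point.*

**The catenoids.** On $\Gamma$, expand in the orthogonal basis $Jf,f$:
$$(g_1,0)=\alpha Jf-cf,\qquad(0,g_2)=\beta Jf+cf .$$
Taking Hermitian products shows that $\alpha,\beta$ are real and
$$\alpha+\beta=a,\qquad\alpha\beta=|c|^2,\qquad g_1g_2=-ac|f|^2 .$$
Let $d$ be a real constant on each component of $\Gamma$, with $|d|$ large. For $x\in\Gamma$, define $\mathcal C_x$ by
$$\zeta\mapsto\gamma(x)-\operatorname{Re}\int_0^\zeta\Big(g_1,\frac{g_2}{1-cd\zeta}\Big)^2d\zeta,\qquad d^{-2}\le|1-cd\zeta|\le d^2,$$
with coefficients evaluated at $x$. Since $g_1g_2/c$ is real, this is a compact piece of an embedded catenoid with vertical axis. It passes through $\gamma(x)$ with normal $n$.

The full catenoid is the image of the one for $d=1$ under the homothety with centre $\gamma(x)$ and ratio $1/d$. The piece $\mathcal C_x$ has height $O(|d|^{-1}\log|d|)$, and its boundary is at distance comparable to $|d|$ from $\gamma(x)$. Its horizontal section through $\gamma(x)$ is a circle of radius $O(1/|d|)$ tangent to $\gamma$. Since $n$ is not vertical, its normal curvature in the direction $\gamma'$ is a nonzero multiple of $d$. So we can fix the size and sign of $d$ such that for all $x\in\Gamma$:

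* **(C1)** $\mathcal C_x\subset\{0<x_3<\varepsilon\}$, and $\partial\mathcal C_x$ lies outside $Q'$.
* **(C2)** $\mathcal C_x$ meets $\gamma(\Gamma)$ only at $\gamma(x)$.
* **(C3)** The normal curvature of $\mathcal C_x$ at $\gamma(x)$ in the direction $\gamma'$, with respect to $n$, exceeds $2\kappa_0+4$, where $\kappa_0$ bounds the curvature of $\gamma$.

### 5.3. An exact solution

For a large integer $N$, mark the points $z_k=(k-\frac12)\pi/N$, $1\le k\le N$, on every component of $\Gamma$. Below, indices run over all marked points, a subscript $k$ on a function means its value at $z_k$, and $\|y\|^2=N^{-1}\sum|y_k|^2$.

**A Cauchy kernel.** By Cartan's Theorem B there is a meromorphic kernel $\mathcal K(z,z')$ for the spin bundle on $S\times S$ whose only singularity is $1/(z-z')$ on the diagonal.

Near $\Gamma\times\Gamma$, define $\mathcal K_0$ as follows. It is $1/(z-z')$ on an arc. It is $\cot(z-z')$ or $1/\sin(z-z')$ on a circle, according to the spin structure. It is zero between different components.

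The matrix $N^{-1}\mathcal K_0(z_k,z_j)$, with zero diagonal, has norm at most $1$. Indeed, its blocks are truncations or periodizations of convolution with $1/(\pi k)$ on $\mathbb Z$, whose symbol is bounded by $1$.

Since $\Gamma$ is Runge, the Oka–Weil theorem lets us subtract a holomorphic kernel from $\mathcal K$ so that $\mathcal K-\mathcal K_0$ is as small as we like on $\Gamma\times\Gamma$. We fix $\mathcal K$ so that the operator $(\mathcal Hy)_k=N^{-1}\sum_{j\ne k}\mathcal K(z_k,z_j)y_j$ satisfies
$$\|\mathcal H\|\max|a|\le c_0<1\quad\text{for all }N.\tag{5.2}$$

**Period parameters.** The vectors $\operatorname{Re}(s_-\odot v)$, $v\in\mathbb C^2$, fill $\mathbb R^3$. Mergelyan approximation on a homology basis therefore gives holomorphic spinors $v^i_-$ near $\Sigma_-$ such that the real period map of $(s_-+\sum b_iv^i_-)^2dz$, as a function of real parameters $b$, has an invertible differential $\mathcal P$ at $b=0$.

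Given $\eta>0$, approximate $(1-aiJ)(1+aiJ)^{-1}v^i_-$ within $\eta$ on $\Gamma$ by holomorphic spinors $v_+^i$ near the planar pieces. The inverse exists because $(iJ)^2=-1$. Put $s^b_\pm=s_\pm+\sum b_iv^i_\pm$, and write $s^b_\pm=f^b\mp ig^b$ near $\Gamma$. Then
$$|g^b-aJf^b|\le C\eta|b|\quad\text{on }\Gamma .$$
Constants multiplying $\eta|b|$ will be independent of $\eta$. The others may depend on $\eta$.

The spinor $f^b-g^b\tan Nz$ is exponentially close to $s^b_\pm$ at a fixed distance from $\Gamma$. Patch these with a cutoff and solve a $\bar\partial$ equation near $S_0$. This gives a meromorphic spinor $s^0$ on $S_0$ that agrees with $f^b-g^b\tan Nz$ near $\Gamma$, and with $s_\pm^b$ elsewhere, up to exponentially small errors. Its poles are the $z_k$, with residues $g^b_k/N$.

**Splitting each pole in two.** Put
$$\vartheta=d/N,\qquad\tilde c_k=c_k(1-\vartheta)^{-1/2},\qquad q_k=\tilde c_k\vartheta,\qquad z_k'=z_k+q_k/N .$$
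For unknowns $F^0_k,F^1_k\in\mathbb C^2$ define
$$A_k=\alpha_kJF_k^0-\tilde c_kF_k^1,\qquad B_k=\beta_kJF_k^1+\tilde c_kF_k^0,\qquad\delta_k=A_k+B_k-g_k^b,$$
$$s=s^0+\frac1N\sum_j\mathcal K(\cdot,z_j)\delta_j+\frac1N\sum_j\big(\mathcal K(\cdot,z_j')-\mathcal K(\cdot,z_j)\big)B_j .\tag{5.3}$$
In the variable $w=N(z-z_k)$ this reads
$$s=\frac{A_k}w+\frac{B_k}{w-q_k}+F_k(w),$$
with $F_k$ holomorphic for $|w|\le\frac32$. We impose the square real-linear system
$$F_k(0)=F_k^0,\qquad F_k(q_k)=F_k^1 .\tag{5.4}$$

This makes the residues of $s^2dz$ real. Indeed, drop the index $k$. The residues in $w$ are $2A\odot(F^0-B/q)$ and $2B\odot(F^1+A/q)$. Since $\alpha\beta=|\tilde c|^2(1-\vartheta)$, direct substitution gives
$$F^0-\frac Bq=\frac\beta{|\tilde c|^2\vartheta}JA,\qquad F^1+\frac Aq=\frac\alpha{|\tilde c|^2\vartheta}JB .$$

To solve (5.4), put $y_k^i=F_k^i-f_k^b$. Then
$$\|\delta-aJy^0\|\le C\|y^1-y^0\|+C\eta|b| .$$
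For $j\ne k$, replacing $z_j$ or $z_k$ by the primed point changes $N^{-1}\mathcal K(z_k,z_j)$ by $O(N^{-3}\operatorname{dist}(z_k,z_j)^{-2})$. These errors form a matrix of norm $O(1/N)$. The regular part of $s^0$ at $z_k$ and at $z_k'$ is $f_k^b+O(1/N)$. So (5.4) takes the form
$$y^i=\mathcal H\delta+O(N^{-1})(1+\|y^0\|+\|y^1\|),\qquad i=0,1,$$
with errors measured in $\|\cdot\|$. Subtracting the two equations bounds $y^1-y^0$. Then (5.2) gives, for large $N$,
$$\|y^0\|+\|y^1\|+\|\delta\|\le C\eta|b|+O(1/N).$$
The same estimate shows that the homogeneous system has only the zero solution. So (5.4) has a unique solution, and it is continuous in $b$.

On fixed cycles in the interior of $\Sigma_-$ that form a basis of $H_1(S_0)$, the real periods of $s^2dz$ are
$$\mathcal Pb+O(|b|^2+\eta|b|)+O(1/N).$$
Fix $\eta$ small. By Brouwer's theorem, these periods vanish for some $b=O(1/N)$.

With this choice $X=\operatorname{Re}\int s^2dz$ is single valued. Normalize it to agree with $X^S$ at one point of each component, away from $\Gamma$. We have
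$$\|y^i\|+\|\delta\|=O(N^{-1}),\qquad A_k=(g_1,0)_k+O(N^{-1/2}),\qquad B_k=(0,g_2)_k+O(N^{-1/2}).\tag{5.5}$$

### 5.4. The shape of the solution

Let $D_k$ be the component of $\{|\sin w|^2\le\frac12\}$ containing $z_k$. Let the *arm* $G_k$ be the part of $D_k$ where $d^{-2}\le|1-q_k/w|\le d^2$. Put
$$M'=S_0\setminus\bigcup\operatorname{int}D_k,\qquad M=M'\cup\bigcup G_k .$$

On $M'$, the Cauchy–Schwarz inequality in (5.3), together with (5.5), gives
$$|s-s^0|\le CN^{-1}\big(\operatorname{dist}(z,\Gamma)+N^{-1}\big)^{-1/2}.$$
Near $\Gamma$ we also have $|s^0-s_\pm|\le Ce^{-2N|\operatorname{Im}z|}+C/N$ on $M'$. Integrating along segments transverse to $\Gamma$, followed by paths of length $O(1/N)$, we get
$$X=X^S+O(1/N)\quad\text{on }M'.\tag{5.6}$$
The convergence is smooth away from $\Gamma$. At distance $O(1/N)$ from $\Gamma$, the surface dilated by $N$ subconverges smoothly to the periodic model. The same estimate of the sums shows that the $F_k$ are uniformly bounded on $D_k$, together with their derivatives in $w$.

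On $G_k$ use the coordinate $\zeta=1/(Nw)$. Then
$$s^2dz=-\Big(A_k+\frac{B_k}{1-Nq_k\zeta}+\frac{F_k}{N\zeta}\Big)^2d\zeta .\tag{5.7}$$
For $|\zeta|\le\zeta_0$, a small constant, put
$$Y_k(\zeta)=-\operatorname{Re}\int_0^\zeta\Big(A_k+\frac{B_k}{1-Nq_k\zeta}\Big)^2d\zeta .$$
In the variable $w$, the remaining terms of (5.7) are $N^{-1}dw$ times
$$\frac{2F^0_k\odot A_k}w+\frac{2F^1_k\odot B_k}{w-q_k}+\text{a bounded holomorphic function}.$$
The sum of the two numerators is the total residue, which is real. Call it $-\mu_k$. Integration gives
$$X=\gamma(z_k)+Y_k(\zeta)+\frac{\mu_k}N\log(N|\zeta|)+O(1/N),\qquad\mu_k=2|f_k\odot g_k|\,n_k+o(1).\tag{5.8}$$

By (5.7) and (5.8), an arm has three kinds of smooth limits after dilation by $1/|\zeta|$:

* an end of the periodic model, if $N|\zeta|$ stays bounded;
* a linearly parametrized punctured plane, if $N|\zeta|\to\infty$ and $\zeta\to0$;
* a catenoid $\mathcal C_x\setminus\{\gamma(x)\}$, if $\zeta$ stays away from $0$.

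In particular, $|X-\gamma(z_k)|+1/N$ is comparable to $|\zeta|$ on $G_k$. For large $N$ the map $X$ is an immersion of $M$. By (5.6) and (C1), it sends $\partial M$ outside $Q$, takes values in $\{x_3<\varepsilon\}$, and approximates $\Sigma$ over $Q\cap\{x_3\le0\}$.

### 5.5. The solution is layered

Let $M_0\subset M'$ be the part lying in $\Sigma_-$ or in fixed thin collars of $\Gamma$ in the planar pieces. As the $C_j$, take first the remaining parts of the planar pieces, and then the arms in any order. We verify (L1) and (L2) for large $N$, arguing along subsequences.

*The main part and the planar pieces.* The map $X^S$ is a bi-Lipschitz embedding of the union of $\Sigma_-\cap S_0$ and the collars. By (5.6), two points of $M_0$ with the same image are at distance $O(1/N)$. After dilation by $N$, the limit near them is a plane or the part $\{\sigma\ge\frac12\}$ of the periodic model. Both are embedded, so the two points coincide.

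The remaining planar pieces converge smoothly to embedded pieces at distinct heights. Their images stay away from $\gamma(\Gamma)$, and the curves along which they are attached contain no double points of $X^S$. So they satisfy (L1) and (L2), and their images miss every $X(\partial D_j)$.

*Each arm is embedded.* Two points of $G_k$ with the same image have comparable $|\zeta|$. Each of the three limits in §5.4 is an embedding, so the two points coincide.

*The arm $G_k$ misses $X(\partial D_j)$ for $j\ne k$.* Suppose that a point $\zeta$ of $G_k$ is mapped into $X(\partial D_j)$. By (5.6), its image is $\gamma(z_j)+O(1/N)$. If $N|\zeta|$ stays bounded, this contradicts (P). If $\zeta$ stays away from $0$, it contradicts (C2).

In the remaining case, $\varrho=|\gamma(z_j)-\gamma(z_k)|$ is comparable to $|\zeta|$, with $\varrho\to0$ and $N\varrho\to\infty$. By (5.8), $Y_k(\zeta)$ has length $(1+o(1))\varrho$, and its direction approaches that of $\pm\gamma'(z_k)$.

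Let $\tilde n$ be the unit normal of $Y_k$ at $0$ that is close to $n_k$. By (5.5), $\tilde n=n_k+O(N^{-1/2})$. Taylor's formula and (C3) give
$$\tilde n\cdot Y_k(\zeta)\ge(\kappa_0+1)\varrho^2,\qquad\tilde n\cdot\big(\gamma(z_j)-\gamma(z_k)\big)\le\kappa_0\varrho^2+C\varrho N^{-1/2}.$$
Taking the $\tilde n$ component of (5.8), we find, with a constant $c_1>0$,
$$\varrho^2+\frac{c_1}N\log(N|\zeta|)\le C\varrho N^{-1/2}+\frac CN\le\varrho^2+\frac{C'}N .$$
This contradicts $N|\zeta|\to\infty$.

So the surface is layered, and Proposition 8 completes the proof of Theorem 9. ∎

## 6. Proof of Theorem 1

In the next three lemmas, $K\subset\operatorname{int}K'$ are compact convex bodies and $O=\operatorname{int}K'\setminus K$.

**Lemma 10 (extension).** *An embedded surface over $K$ can be approximated over $K$ by embedded surfaces over $K'$.*

*Proof.* The surface is embedded over some polytope $H_1\cap\dots\cap H_p\supset K$, where the $H_i$ are closed half-spaces. For $j=1,\dots,p$, apply Theorem 9 with the half-space $H_j$ and $Q=K'\cap\bigcap_{i>j}H_i$. ∎

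**Lemma 11 (length).** *There is a compact set $E\subset O$ such that every path from $K$ to $\partial K'$ that avoids $E$ has length at least $1$, and such that the surfaces in Lemma 10 can be chosen disjoint from $E$.*

*Proof.* We follow the labyrinth construction of [AGL]. Choose a smooth, positively curved convex body $B$ with $K\subset B\subset\operatorname{int}K'$. Let $n$ be its outer normal and $\operatorname{d}$ the signed distance from $\partial B$. Fix $\delta>0$ so small that $\{\operatorname{d}\le2\delta\}\subset\operatorname{int}K'$ and the maps $x\mapsto x+tn(x)$ are 2-Lipschitz for $0\le t\le\delta$. There is a constant $C$ such that, for $y=x+tn(x)$ and small $\varrho$,
$$\operatorname{d}(y')\le t+n(x)\cdot(y'-y)+C\varrho^2\qquad\text{if }|y'-y|\le\varrho .\tag{6.1}$$

Take a maximal $\varrho/20$-separated subset of $\partial B$. For a large constant $\Lambda$, split it into $m$ classes that are each $\Lambda\varrho$-separated, with $m$ independent of $\varrho$. For each level $t_i=2C\varrho^2i\in(0,\delta]$ and each $x$ in class $i\bmod m$, take the closed disc of radius $\varrho$ centred at $x+t_in(x)$ and orthogonal to $n(x)$. Let $E$ be the union of these discs.

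Consider a path of length less than $\varrho/4$ from $\{\operatorname{d}=t_i\}$ to $\{\operatorname{d}=t_{i+m}\}$. For small $\varrho$, it stays within $\varrho/2$ of the centre of a disc at some level $t_j$ with $i\le j<i+m$. It starts on or below the plane of that disc, and by (6.1) it ends above that plane. So it meets the disc. A path from $K$ to $\partial K'$ crosses at least $c\varrho^{-2}$ disjoint such shells. If it avoids $E$, its length is at least $c/(4\varrho)$, which exceeds $1$ for small $\varrho$.

Order the discs by level. We claim that $K$ and all earlier discs lie strictly below the plane of each disc. For $K$ and for lower levels this follows from (6.1) and convexity. For a disc at the same level whose centre is at distance $R\ge\Lambda\varrho$, the height above the plane is at most $-c'R^2+C'R\varrho$, which is negative for large $\Lambda$.

Start with a surface from Lemma 10 and apply Theorem 9 once for each disc, in this order. Take $Q=K'$ and a thin slab that separates the disc from $K$ and the earlier discs. Each step clears the current disc. If the approximation is close enough, the earlier discs stay clear. ∎

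**Lemma 12 (topology).** *The surfaces $\Sigma'$ in Lemma 10 can instead be chosen with the following two properties. The surface $\Sigma'\cap O$ has positive genus. For some polytope $P$ with $K\subset\operatorname{int}P$ and $P\subset\operatorname{int}K'$, the set $\Sigma'\cap\partial P$ lies in one component of $\Sigma'\cap O$.*

*Proof.* Take a surface from Lemma 10, and choose $P$ with face planes transverse to it. The disjoint union of the surface and the face planes is layered over $K'$, with every $\partial C_j$ empty. The planes miss $K$. Apply Proposition 8.

For an immersion $X$, say that two components of $X^{-1}(O)$ *cross* if one contains a short arc passing from one side of a small disc in the other to the opposite side. Initially, any two components whose images meet $\partial P$ are joined by a finite chain of crossing components, namely through the faces of $P$.

By compactness, this property persists under small perturbations. It also persists under the surgeries, because the inserted tower joins all four half-sheets near every point of the double curve. The final surface is embedded and has no crossings. So only one component of $\Sigma'\cap O$ meets $\partial P$.

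Some surgery takes place along a curve that meets $O$, since adjacent face planes cross there. The last such surgery leaves a handle in $O$. ∎

*Proof of Theorem 1.* If no surface $\Sigma$ is given, start with the empty surface. Exhaust $D$ by compact convex bodies $K_j\subset\operatorname{int}K_{j+1}$, such that $K\subset\operatorname{int}K_1$ and $\Sigma_1=\Sigma$ is embedded over $K_1$.

Inductively choose $\Sigma_{j+1}$ embedded over $K_{j+1}$ and approximating $\Sigma_j$ over $K_j$. Use Lemma 11 for odd $j$, with labyrinth $E_j$, and Lemma 12 for even $j$, with polytope $P_j$.

Embeddedness over a compact set and the conclusions of these lemmas are stable under small smooth perturbations. So if the errors decrease fast enough, $\Sigma_j$ converges smoothly and with multiplicity one on compact subsets of $D$. The limit $\Sigma_\infty$ is a properly embedded minimal surface in $D$ that retains all these conclusions. It is as close to $\Sigma$ near $K$ as we wish.

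By properness, a divergent path in $\Sigma_\infty$ leaves every $K_j$. It avoids every $E_j$, so it has infinite length. Thus $\Sigma_\infty$ is complete.

Every component of $\Sigma_\infty$ is noncompact, so it meets $\partial P_j$ for all large even $j$. By Lemma 12 there is only one component. The same argument shows that $\Sigma_\infty\setminus K_i$ has only one component with noncompact closure, so $\Sigma_\infty$ has one end. It has a handle in infinitely many disjoint shells, so its genus is infinite. ∎

## References

[AF] A. Alarcón, F. Forstnerič, *The Calabi–Yau problem for Riemann surfaces with finite genus and countably many ends*, arXiv:1904.08015.

[AGL] A. Alarcón, J. Globevnik, F. J. López, *A construction of complete complex hypersurfaces in the ball with control on the topology*, J. Reine Angew. Math. 751 (2019).

[Al] A. Alarcón, *Complete minimal surfaces with Cantor ends in minimally convex domains*, arXiv:2410.13687.

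[AM] S. Aryan, A. D. McWeeney, *On the Calabi–Yau conjectures for minimal hypersurfaces in higher dimensions*, arXiv:2602.16048.

[CM] T. H. Colding, W. P. Minicozzi II, *The Calabi–Yau conjectures for embedded surfaces*, Ann. of Math. 167 (2008).

[FMM] L. Ferrer, F. Martín, W. H. Meeks III, *Existence of proper minimal surfaces of arbitrary topological type*, Adv. Math. 231 (2012).

[Fo] F. Forstnerič, *The Calabi–Yau problem for minimal surfaces with Cantor ends*, Rev. Mat. Iberoam. 39 (2023).

[Gl] J. Globevnik, *A complete complex hypersurface in the ball of $\mathbb C^N$*, Ann. of Math. 182 (2015).

[K1] N. Kapouleas, *Complete embedded minimal surfaces of finite total curvature*, J. Differential Geom. 47 (1997).

[K2] N. Kapouleas, *Doubling and desingularization constructions for minimal surfaces*, arXiv:1012.5788.

[Ma] B. Malgrange, *Existence et approximation des solutions des équations aux dérivées partielles et des équations de convolution*, Ann. Inst. Fourier 6 (1956).

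[MM] F. Martín, S. Morales, *Complete proper minimal surfaces in convex bodies of $\mathbb R^3$*, Duke Math. J. 128 (2005).

[MPR] W. H. Meeks III, J. Pérez, A. Ros, *The embedded Calabi–Yau conjecture for finite genus*, Duke Math. J. 170 (2021).

[MR] S. Montiel, A. Ros, *Schrödinger operators associated to a holomorphic map*, Lecture Notes in Math. 1481 (1991).

[Na] N. Nadirashvili, *Hadamard's and Calabi–Yau's conjectures on negatively curved and minimal surfaces*, Invent. Math. 126 (1996).

[Si] L. Simon, *Schauder estimates by scaling*, Calc. Var. Partial Differential Equations 5 (1997).

[Tr] M. Traizet, *Construction de surfaces minimales en recollant des surfaces de Scherk*, Ann. Inst. Fourier 46 (1996).

[Ya] S.-T. Yau, *Review of geometry and analysis*, in Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000.
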